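\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\rep}{\mathrm{rep}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Wcal}{\mathcal{W}}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1}}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{fact}{Fact}[section]
\numberwithin{equation}{section}

\begin{document}

\title{The Size of 2-Dimensional Weak $\eps$-Nets for Orthogonal Ranges\\
and Rectangle Piercing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract} \small
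We consider weak $\eps$-nets for axis-parallel rectangles. Given a set $P$
of $n$ points in the plane, the task is to find few points that meet every
rectangle containing at least $\eps n$ points of $P$. If the chosen points
must belong to $P$, then $\Theta(\frac1\eps\log\log\frac1\eps)$ of them are
needed in the worst case. Pach and Tardos left open whether this remains
true when the points may be placed anywhere.

We prove that $O(\frac1\eps)$ points suffice, which is optimal. It follows
that the piercing number of a family of axis-parallel rectangles is within a
constant factor of its fractional piercing number. We also obtain a
randomized polynomial-time constant-factor approximation algorithm for
piercing rectangles, improving the ratio $O(\log\log\mathrm{OPT})$ of Aronov,
Ezra and Sharir. These results come from an analogue of {\em binary nets} for
arbitrary measures. The main step is a counting argument, which shows that
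the large discrepancies of a random coloring can be {\em repaired} by a
measure of very small total mass.
\end{abstract}

\section{Introduction}
Many geometric algorithms begin by replacing a large point set with a small
one that meets every range holding many of the original points. We look at
this task for orthogonal ranges in the plane, and ask how small the
replacement can be if its points may be placed freely. Throughout, a
{\em rectangle} is closed and axis-parallel. Let $P$ be a set of $n$ points
and let $0<\eps\le1$. A set $S\subset\mathbb{R}^2$ is a {\em weak $\eps$-net}
for $P$ if it meets every rectangle $R$ with $\abs{P\cap R}\ge\eps n$.
Cutting a point set into vertical strips shows that $\Omega(\frac1\eps)$
points are necessary. The question is whether that many are always enough.

The same question arises in optimization. In the {\em piercing problem} we
are given a finite family of rectangles, and we want a smallest point set
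that meets all of them. Weak nets of size $O(\frac1\eps)$ are what is needed
to round the natural linear program for this problem with only a constant
loss.

\subsection{Background and related results}

\paragraph{$\eps$-nets and weak $\eps$-nets.}
An {\em $\eps$-net} is a weak $\eps$-net that is a subset of $P$. The theorem
of Haussler and Welzl~\cite{HW} gives $\eps$-nets of size
$O(\frac1\eps\log\frac1\eps)$ for rectangles. Aronov, Ezra and
Sharir~\cite{AES} reduced this to $O(\frac1\eps\log\log\frac1\eps)$, and
Ezra~\cite{Ezra} obtained weak nets of the same size for boxes in every fixed
dimension. Pach and Tardos~\cite{PT} proved that the planar bound is tight
for $\eps$-nets, and left open whether their lower bound extends to weak
nets. To our knowledge, the best published bounds for weak nets in the plane
are $\Omega(\frac1\eps)$ and $O(\frac1\eps\log\log\frac1\eps)$.

\paragraph{Piercing rectangles.}
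For a finite family $\Fcal$ of rectangles, let $\tau$ be the smallest size of
a piercing set, and let $\nu$ be the largest number of pairwise disjoint
members. The {\em fractional piercing number} $\tau^*$ is the smallest total
mass of a measure that gives mass at least $1$ to every member. Clearly
$\nu\le\tau^*\le\tau$. Computing $\tau$ is NP-hard~\cite{FPT}. The connection
between nets and hitting sets~\cite{BG,ERS} turns the nets of~\cite{AES} into
an $O(\log\log\tau)$-approximation; see~\cite{AHRS} for faster algorithms.
Constant ratios are known for special families, such as fat
rectangles~\cite{Chan} and rectangles that meet a monotone curve~\cite{CF}.
For $\nu$, Mitchell~\cite{Mitchell} gave a constant-factor approximation in
general. Gy\'arf\'as and Lehel~\cite{GL} asked whether $\tau=O(\nu)$, and
Correa et al.~\cite{CFPS} proved $\tau=O(\nu(\log\log\nu)^2)$.

\paragraph{Combinatorial discrepancy.}
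For a coloring $\chi:P\to\{-1,+1\}$, write $\chi(P\cap R)$ for the sum of the
colors in $R$. A standard way to thin out $P$ is to keep one color class and
repeat~\cite{Mat}. Each round changes the scaled count in $R$ by
$\abs{\chi(P\cap R)}$. For rectangles this error cannot be bounded by a
constant: in the worst case its optimal value is
$\Theta(\log^{3/2}n)$~\cite{Nik,Wei}. Repeated random halving also underlies
quasi-uniform sampling~\cite{Var}, and the plan of first sampling and then
fixing the ranges that were missed appears in~\cite{CV,AES}.

\paragraph{Binary nets.}
Let $n$ be a power of two. A {\em canonical cell} is a dyadic rectangle of
area $1/n$ in the unit square, and a {\em binary net} is a set of $n$ points
with one point in each canonical cell. Every rectangle of area at least
$16/n$ in the square contains a canonical cell, so binary nets are weak nets
of linear size for the uniform measure. There are $n(\log_2n+1)$ canonical
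cells, and $n$ points can serve all of them because any two cells that meet
{\em cross}: one is wider and the other is taller. Wei and Yi~\cite{WY} use
this structure to describe each binary net by a bit vector. They also show
that binary nets have combinatorial discrepancy $\Omega(\log n)$, and they
derive a tight space bound for approximate range counting by counting bit
vectors. The covering property of binary nets is our starting point.

\paragraph{Crossing rectangles.}
Crossing defines a partial order on rectangles, which was already used by
Asplund and Gr\"unbaum~\cite{AG}. Treating crossings and corner intersections
separately is a standard device for independent sets~\cite{LNO,CC}. Replacing
two intersecting rectangles by a crossing pair is the uncrossing operation of
Frank and Jord\'an~\cite{FJ}; see Soto and Telha~\cite{ST} for its geometric
form. That a point set supports only exponentially many crossing-free
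structures goes back to Ajtai et al.~\cite{ACNS}, and a version for
rectangular partitions is in~\cite{ABP}. We use all of these ideas, and prove
the forms that we need.

\subsection{Our results}
We show that every planar point set has a weak $\eps$-net of size
$O(\frac1\eps)$ for rectangles. This answers the question of Pach and Tardos.
We also show that $\tau=O(\tau^*)$ for every family of rectangles, and that a
piercing set of size $O(\tau^*)$ can be found in expected polynomial time. As
a corollary, $\tau=O(\nu\log\log\nu)$. We do not settle whether
$\tau=O(\nu)$, and we make no attempt to optimize constants.

These statements follow from one theorem, which extends the covering property
of binary nets to an arbitrary measure $\mu$. For every fixed $\delta>0$,
there is a multiset whose size is at most $1+\delta$ times the mass of $\mu$,
and which has at least $\mu(R)-O(1)$ points in every rectangle $R$.

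The proof halves the measure repeatedly, using random colorings. Some
rectangles lose too much at each step, and the discrepancy lower bounds above
suggest that a better coloring will not prevent this. We therefore compensate
them with an additional {\em repair measure}, which may lie outside the point
set. The heart of the paper is the proof that the repair is cheap.

Here we use two ideas that have parallels in~\cite{WY}: crossing cells can
share their points, and a question about discrepancy can be decided by
counting short descriptions. The cost of the repair is the value of a linear
program. We show that its dual has an optimal solution that resembles a
system of canonical cells, in that its rectangles are almost always either
crossing or disjoint. Crossing rectangles are paid for together, so only
disjoint ones matter. A family of $m$ disjoint rectangles spanned by $n$
points can be described with $O(m\log\frac{2n}{m})$ bits. Thus there are too
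few such families for a random coloring to have large discrepancy on all the
members of a big one.

\section{Weak Nets and Piercing Sets}
\label{sec:applications}
In this section, we state the covering theorem and derive its consequences.
A {\em measure} is a function $\mu:\mathbb{R}^2\to[0,\infty)$ with finite
support. We write $\mu(R)$ for its mass in $R$ and $\norm{\mu}$ for its total
mass. Points of a multiset are always counted with multiplicity.

\begin{definition}
A multiset $S$ is an {\em $h$-cover} of $\mu$ if
$\abs{S\cap R}\ge\mu(R)-h$ for every rectangle $R$.
\end{definition}

\begin{theorem}
\label{thm:cover}
For every $0<\delta\le1$ there is an $h=O(\frac1\delta\log\frac2\delta)$ such
that every measure $\mu$ has an $h$-cover of size at most
$(1+\delta)\norm{\mu}$. For fixed $\delta$ and rational $\mu$, a randomized
algorithm finds such a cover in expected time polynomial in $\norm{\mu}$ and
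the encoding length of $\mu$.
\end{theorem}

The proof is given in Section~\ref{sec:upper}. For the applications below, we
take $\delta=1$ and let $h$ be a corresponding integer constant.

\begin{theorem}
\label{thm:net}
Every finite set $P$ in the plane has a weak $\eps$-net of size
$O(\frac1\eps)$ for rectangles.
\end{theorem}

\begin{proof}
Give each of the $n$ points of $P$ mass $\frac{h+1}{\eps n}$. A rectangle
with at least $\eps n$ points has mass at least $h+1$, so it meets every
$h$-cover. By Theorem~\ref{thm:cover}, there is one of size at most
$2(h+1)/\eps$.
\end{proof}

\begin{theorem}
\label{thm:piercing}
Every finite family $\Fcal$ of rectangles satisfies $\tau=O(\tau^*)$. A
piercing set of size $O(\tau^*)$ can be computed in expected polynomial time.
\end{theorem}

\begin{proof}
Consider the grid formed by the lines through the sides of the rectangles. A
point that lies in some members of $\Fcal$ can be moved to the lower left
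corner of their intersection, which is a grid point. Hence an optimal
fractional piercing measure $\mu$ is given by a linear program of polynomial
size, and $\norm{\mu}=\tau^*\le\abs{\Fcal}$. An $h$-cover of $(h+1)\mu$ meets
every member of $\Fcal$. Theorem~\ref{thm:cover} finds one of size at most
$2(h+1)\tau^*$.
\end{proof}

For the next corollary we need a theorem of Chalermsook and
Walczak~\cite{CW}: if no point lies in more than $\omega\ge2$ members of a
finite list of rectangles, then the list can be partitioned into
$O(\omega\log\omega)$ classes of pairwise disjoint rectangles. The way in
which the two bounds are combined follows~\cite{CFPS}.

\begin{corollary}
Every finite family of rectangles satisfies $\tau=O(\nu\log\log(\nu+4))$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:piercing}, it is enough to bound $\tau^*$, and we may
assume $\tau^*\ge16$. By duality, there are nonnegative weights $w(R)$ on
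$\Fcal$ with sum $\tau^*$ such that the rectangles through any point have
total weight at most $1$. Let $L=\lceil\log_2\tau^*\rceil$, and draw
$M=\lceil L\tau^*\rceil\le2^{2L}$ rectangles independently with probabilities
$w(R)/\tau^*$.

The maximum depth of the sample is attained where the line through the left
side of one sampled rectangle meets the line through the bottom side of
another, possibly the same one. Fix these two draws. The number of other
draws that contain the point is binomial with mean at most $2L$, so it
exceeds $12L$ with probability at most $2^{-12L}$. There are only
$M^2\le2^{4L}$ pairs, so some sample has depth at most $12L+2$. The theorem
of~\cite{CW} then gives
$\nu=\Omega(M/(L\log L))=\Omega(\tau^*/\log\log\tau^*)$, and the claim
follows.
\end{proof}

We remark that $h$ must grow as $\delta$ tends to $0$ in
Theorem~\ref{thm:cover}. Let $n$ be the largest integer below $1/\delta$.
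Divide the unit square into $n\times n$ equal squares, and put mass $1/n$ at
each center. A cover of size at most $(1+\delta)n$ has at most $n$ points,
and we may assume that it consists of exactly $n$ points of the unit square.
The complement of a rectangle anchored at the origin is a union of two
rectangles. So the count in any anchored rectangle is within $2h+2$ of $n$
times its area. By Schmidt's theorem~\cite{Schmidt}, this forces
$h=\Omega(\log\frac1\delta)$.

\section{Upper Bound for Covers}
\label{sec:upper}
This section contains the proof of Theorem~\ref{thm:cover}. The horizontal
and vertical lines through the support of $\mu$ form a grid. Adding lines if
necessary, we identify it with $G=\{1,\ldots,g\}^2$. All points and measures
that we construct lie on $G$. From now on, a rectangle is therefore a product
$X\times Y$ of two nonempty intervals of $\{1,\ldots,g\}$.

The proof rests on the following theorem about random colorings. Different
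copies of a point in a multiset are colored separately.

\begin{theorem}
\label{thm:repair}
Let $P$ be a multiset of $n$ points of $G$, let $0<\eta\le\frac12$, and let
$\theta\ge\frac{172}{\eta}\ln\frac1\eta$. For a coloring $\chi$ of $P$, let
the {\em repair cost} $\rep(\chi)$ be the smallest total mass of a measure
$\rho$ on $G$ such that
\begin{equation}
\label{eqn:repair}
\rho(R)\ge\chi(P\cap R)-\eta\abs{P\cap R}-\theta
\qquad\text{for every rectangle }R.
\end{equation}
If the colors are independent and uniform, then $\E\,\rep(\chi)\le\eta n$.
\end{theorem}

Let us first see why this is enough.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Let $\eta=\delta/20$. For $j\ge1$, put $\eta_j=\frac{\eta}{j(j+1)}$ and
$\theta_j=\lceil\frac{172}{\eta_j}\ln\frac1{\eta_j}\rceil$. Then
\[
\sum_{j\ge1}\eta_j=\eta,\qquad
h_0:=\sum_{j\ge1}2^{-j}\theta_j=O\Big(\frac1\delta\log\frac2\delta\Big).
\]

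\paragraph{One round.}
Given a measure $\mu$ on $G$ with $\norm{\mu}>1$, we construct a random
multiset $S$ and a random measure $\rho$ such that
\begin{equation}
\label{eqn:round}
\abs{S\cap R}+\rho(R)\ge\mu(R)-h_0\quad\text{for all }R,\qquad
\E\abs{S}\le(1+3\eta)\norm{\mu},\qquad
\E\norm{\rho}\le2\eta\norm{\mu}.
\end{equation}
Let $J$ be the least integer with $2^J\ge g^2/\eta$. Let $P_J$ contain
$\lceil2^J(1+2\eta)\mu(z)\rceil$ copies of each $z\in G$. Then
$2^{-J}\abs{P_J}\le(1+3\eta)\norm{\mu}$.

For $j=J,\ldots,1$, color $P_j$ at random by $\chi_j$, and let $P_{j-1}$
consist of the points of color $-1$. Let $\rho_j$ be a cheapest solution
of~\eqref{eqn:repair} for $P_j$ and $\chi_j$, with parameters $\eta_j$ and
$\theta_j$. Since $2\abs{P_{j-1}\cap R}=\abs{P_j\cap R}-\chi_j(P_j\cap R)$,
we have
\[
2^{-(j-1)}\abs{P_{j-1}\cap R}+2^{-j}\rho_j(R)
\ge(1-\eta_j)\,2^{-j}\abs{P_j\cap R}-2^{-j}\theta_j .
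\]
Set $S=P_0$ and $\rho=\sum_{j=1}^J2^{-j}\rho_j$. All the $\rho_j$ are
nonnegative, so combining these inequalities gives
\[
\abs{S\cap R}+\rho(R)
\ge\prod_{j=1}^J(1-\eta_j)\cdot2^{-J}\abs{P_J\cap R}-h_0
\ge(1-\eta)(1+2\eta)\mu(R)-h_0\ge\mu(R)-h_0 .
\]
Moreover, $\E\,2^{-j}\abs{P_j}=2^{-J}\abs{P_J}$ for every $j$. This gives the
bound on $\E\abs{S}$. By Theorem~\ref{thm:repair}, it also gives
$\E\norm{\rho}\le\sum_j\eta_j(1+3\eta)\norm{\mu}\le2\eta\norm{\mu}$. Thus
\eqref{eqn:round} holds.

\paragraph{Repeating the round.}
Let $\mu^{(0)}=\mu$. As long as $\|\mu^{(t)}\|>1$, run one round on
$\mu^{(t)}$ to get $S^{(t)}$ and $\rho^{(t)}$, and set
$\mu^{(t+1)}=2\rho^{(t)}$. Regard all measures after the last one as zero.
By~\eqref{eqn:round}, $\E\|\mu^{(t)}\|\le(4\eta)^t\norm{\mu}$. Hence the
process stops almost surely, at some time $T$ with $\|\mu^{(T)}\|\le1$.

Let $S$ be the multiset union of $S^{(0)},\ldots,S^{(T-1)}$. For every
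rectangle $R$,
\[
\abs{S\cap R}\ge\sum_{t<T}2^{-t}\,|S^{(t)}\cap R|
\ge\sum_{t<T}\Big(2^{-t}\mu^{(t)}(R)-2^{-t-1}\mu^{(t+1)}(R)-2^{-t}h_0\Big)
\ge\mu(R)-1-2h_0 .
\]
So $S$ is an $h$-cover with $h=2h_0+1$. Its expected size is at most
$\frac{1+3\eta}{1-4\eta}\norm{\mu}\le(1+\frac\delta2)\norm{\mu}$. By Markov's
inequality, $\abs{S}\le(1+\delta)\norm{\mu}$ with probability at least
$\delta/4$. We restart until this happens.

For the running time, take $\delta$ to be a fixed rational. A round colors
$O(Jg^2\|\mu^{(t)}\|)$ points and solves $J$ linear programs, each with $g^2$
variables and at most $g^4$ constraints. The data of these programs come from
the integer multiplicities of the $P_j$, so bit lengths do not build up from
round to round. Both the expected number of rounds and
$\sum_t\E\|\mu^{(t)}\|$ are $O(\norm{\mu})$. The expected time is therefore
polynomial.
\end{proof}

It remains to prove Theorem~\ref{thm:repair}. We fix $P$, $\eta$ and $\theta$
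for the rest of the paper. In Section~\ref{sec:crossing} we bound the repair
cost of any coloring in terms of disjoint rectangles with large discrepancy.
In Section~\ref{sec:bits} we count families of disjoint rectangles, and in
Section~\ref{sec:random} we put the two together.

\subsection{Definitions}
We begin with the property of canonical cells that makes binary nets
possible.

\begin{definition}
For rectangles $R=X\times Y$ and $R'=X'\times Y'$, write $R\preceq R'$ if
$X\supseteq X'$ and $Y\subseteq Y'$. This is a partial order. Two rectangles
{\em cross} if they are comparable. An {\em antichain} is a family in which
no two distinct members cross.
\end{definition}

\begin{fact}
\label{fact:cross}
{\em (i)} The members of a chain have a common point of $G$.
{\em (ii)} If two rectangles intersect and do not cross, then one of them
contains a corner of the other.
\end{fact}

For (i), take a point in the product of the smallest horizontal interval and
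the smallest vertical interval of the chain. For (ii), suppose that $R'$
meets $R$ but contains no corner of $R$. Then $X'$ contains no endpoint of
$X$, or $Y'$ contains no endpoint of $Y$. Hence $X'\subsetneq X$ or
$Y'\subsetneq Y$. If $R$ also contains no corner of $R'$, then likewise
$X\subsetneq X'$ or $Y\subsetneq Y'$. The two inclusions must concern
different coordinates, so the rectangles cross.

\begin{definition}
Let $R=X\times Y$ and $R'=X'\times Y'$ intersect. Their {\em uncrossing} is
the pair of rectangles
\[
R_{\rm wide}=(X\cup X')\times(Y\cap Y'),\qquad
R_{\rm tall}=(X\cap X')\times(Y\cup Y').
\]
Their {\em corner region} is
\[
K(R,R')=\big((X\setminus X')\times(Y\setminus Y')\big)\ \cup\
\big((X'\setminus X)\times(Y'\setminus Y)\big).
\]
\end{definition}

Uncrossing loses the corner region and nothing else. It also decreases the
quantity $\phi(X\times Y)=\sqrt{\abs{X}\abs{Y}}$, which we use to break ties.

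\begin{fact}
\label{fact:uncross}
If $R$ and $R'$ intersect, then
\begin{equation}
\label{eqn:indicator}
\mathbf{1}_{R_{\rm wide}}+\mathbf{1}_{R_{\rm tall}}
=\mathbf{1}_R+\mathbf{1}_{R'}-\mathbf{1}_{K(R,R')}.
\end{equation}
If in addition they do not cross, then
$\phi(R_{\rm wide})+\phi(R_{\rm tall})<\phi(R)+\phi(R')$.
\end{fact}

\begin{proof}
Split $X\cup X'$ into $X\cap X'$, $X\setminus X'$ and $X'\setminus X$, and
split $Y\cup Y'$ in the same way. The two sides of~\eqref{eqn:indicator}
agree on each of the nine products.

For the second claim, let $x,x',x_0,x_1$ be the square roots of the sizes of
$X$, $X'$, $X\cap X'$ and $X\cup X'$. Define $y,y',y_0,y_1$ similarly. We
have $x_0^2+x_1^2=x^2+x'^2$ and
$(xx')^2-(x_0x_1)^2=\abs{X\setminus X'}\abs{X'\setminus X}$. Hence
$x_0+x_1\le x+x'$, with equality only if $X$ and $X'$ are nested. The same
holds for the vertical intervals. Therefore
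\begin{align*}
x_1y_0+x_0y_1&\le(x+x'-x_0)y_0+x_0(y+y'-y_0)\\
&=xy+x'y'-(x-x_0)(y-y_0)-(x'-x_0)(y'-y_0).
\end{align*}
Since $x_0,y_0>0$, the first step is strict unless both pairs of intervals
are nested. If both are nested and the rectangles do not cross, then one
rectangle is strictly larger in both coordinates. In that case one of the two
subtracted products is positive, and the other is zero.
\end{proof}

Finally, we name the rectangles that need repair.

\begin{definition}
A rectangle $R$ is {\em tight} if it contains a point of $P$ and is the
bounding box of $P\cap R$. Its {\em excess} under a coloring $\chi$ is
\[
v(R)=\chi(P\cap R)-\eta\abs{P\cap R}-\theta .
\]
For $k\ge1$, let $D_k(\chi)$ be the largest size of a family of pairwise
disjoint tight rectangles, each of which contains exactly $k$ points of $P$
and has positive excess.
\end{definition}

\subsection{Repair cost and crossing rectangles}
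\label{sec:crossing}
The goal of this subsection is the following lemma, which holds for every
coloring. The factor in front of $D_k(\chi)$ depends only on $k$. In
particular, it does not grow with $n$ or with the size of the grid.

\begin{lemma}
\label{lem:cost}
For every coloring $\chi$, we have
$\rep(\chi)\le9\sum_{k\ge1}(k+1)^4D_k(\chi)$.
\end{lemma}

A {\em packing} is an assignment of weights $w(R)\ge0$ to the rectangles such
that $\sum_{R\ni z}w(R)\le1$ for every $z\in G$. By linear programming
duality,
\begin{equation}
\label{eqn:dual}
\rep(\chi)=\max_w\sum_Rw(R)\,v(R),
\end{equation}
where $w$ ranges over all packings. The packings that attain this maximum
form a compact set. Among them, fix one that minimizes
$\Phi(w)=\sum_Rw(R)\phi(R)$, and let $\Wcal$ be the family of rectangles to
which it gives positive weight.

\begin{lemma}
\label{lem:extremal}
{\em (i)} Every member of $\Wcal$ is tight and has positive excess.
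{\em (ii)} If $R,R'\in\Wcal$ intersect and do not cross, then $K(R,R')$
contains a point of $P$.
\end{lemma}

\begin{proof}
We show that otherwise there is another packing with a smaller value of
$\Phi$ and with an objective value in~\eqref{eqn:dual} that is no smaller.

If $R\in\Wcal$ has $v(R)\le0$, set its weight to zero. Thus every
$R\in\Wcal$ has positive excess, and so it contains a point of $P$. If such
an $R$ is not tight, move its weight to the bounding box of $P\cap R$. This
box lies strictly inside $R$ and has the same excess. This proves (i).

For (ii), suppose that $K(R,R')$ contains no point of $P$, and let
$t=\min\{w(R),w(R')\}>0$. Subtract $t$ from the weights of $R$ and $R'$, and
add $t$ to the weights of $R_{\rm wide}$ and $R_{\rm tall}$.
By~\eqref{eqn:indicator}, the total weight on a point of $G$ does not
increase, so we again have a packing. Now $v(R)+\theta$ is the sum of
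$\chi(p)-\eta$ over the points $p\in P\cap R$. Since no point of $P$ lies in
the corner region, \eqref{eqn:indicator} gives
\[
v(R_{\rm wide})+v(R_{\rm tall})=v(R)+v(R').
\]
The objective value is thus unchanged, while $\Phi$ decreases by
Fact~\ref{fact:uncross}.
\end{proof}

Let $\Wcal_k$ consist of the members of $\Wcal$ that contain exactly $k$
points of $P$. An antichain of canonical cells covers no point twice. The
next lemma is the corresponding statement for $\Wcal_k$.

\begin{lemma}
\label{lem:depth}
If $\Acal\subseteq\Wcal_k$ is an antichain, then every $z\in G$ lies in at
most $(k+1)^3$ members of $\Acal$.
\end{lemma}

\begin{proof}
Let $z=(z_1,z_2)$. Partition $G$ into four quadrants according to whether the
first coordinate is at least $z_1$ and whether the second is at least $z_2$.
To each member of $\Acal$ that contains $z$, assign the vector that lists its
number of points of $P$ in each quadrant. The four entries sum to $k$, so at
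most $(k+1)^3$ vectors are possible. We claim that distinct members receive
distinct vectors.

Let $R=X\times Y$ and $R'=X'\times Y'$ be two members that contain $z$. By
Lemma~\ref{lem:extremal}(ii), and after exchanging their names if necessary,
there is a point $p=(p_1,p_2)$ of $P$ with $p_1\in X\setminus X'$ and
$p_2\in Y\setminus Y'$. Let $Q$ be the quadrant that contains $p$, and let
$(a,b)\in R'\cap Q$. The interval $X'$ contains $z_1$ and $a$ but not $p_1$,
so $a$ lies between $z_1$ and $p_1$. Both of these belong to $X$, and hence
$a\in X$. In the same way $b\in Y$. Thus $R'\cap Q\subseteq R\cap Q$, and $p$
belongs to the second set but not to the first. So $R$ has more points of $P$
in $Q$ than $R'$ does.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
Fix $k$, put $\Delta=(k+1)^3$, and let $\Acal$ be a largest antichain in
$\Wcal_k$. If two members of $\Acal$ intersect, then one contains a corner of
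the other, by Fact~\ref{fact:cross}(ii). Each member has at most four
corners, and each corner lies in at most $\Delta$ members by
Lemma~\ref{lem:depth}. So the intersection graph of $\Acal$ has at most
$4\Delta\abs{\Acal}$ edges. By Tur\'an's theorem, $\Acal$ contains at least
$\abs{\Acal}/(8\Delta+1)$ pairwise disjoint rectangles. These are tight and
have positive excess by Lemma~\ref{lem:extremal}(i). It follows that
\[
\abs{\Acal}\le9(k+1)^3D_k(\chi).
\]

By Dilworth's theorem~\cite{Dilworth}, $\Wcal_k$ can be partitioned into
$\abs{\Acal}$ chains. The members of a chain have a common point by
Fact~\ref{fact:cross}(i), so their total weight is at most $1$. Hence
$\Wcal_k$ has total weight at most $\abs{\Acal}$. Each of its members has
excess at most $k$, and~\eqref{eqn:dual} gives
\[
\rep(\chi)=\sum_{k\ge1}\sum_{R\in\Wcal_k}w(R)\,v(R)
\le9\sum_{k\ge1}k(k+1)^3D_k(\chi). \qedhere
\]
\end{proof}

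\subsection{A bit vector representation for disjoint rectangles}
\label{sec:bits}
Naming a single tight rectangle may take $\Omega(\log n)$ bits. We now show
that the cost per rectangle is much smaller for a large disjoint family.

\begin{lemma}
\label{lem:count}
For $1\le m\le n$, there are at most $(5n/m)^{4m}$ families of $m$ pairwise
disjoint tight rectangles.
\end{lemma}

\begin{proof}
Number the $n$ points of $P$ once and for all in nondecreasing order of their
first coordinates. Let $\Dcal$ be a family as in the lemma. For each member,
choose a {\em group} of at most four points of $P$ whose bounding box is that
member. Let $T$ be the union of the groups, so $\abs{T}\le4m$. We record $T$
as a bit vector of length $n$. It remains to record how $T$ splits into
groups.

Scan $T$ in order. Call the first point of a group its {\em leader}, and call
a group {\em open} if its leader has been scanned but its last point has not.
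Let $p$ be the next point, and suppose that it is not a leader. The rectangle
of every open group meets the column of $p$. These rectangles are disjoint,
so their vertical intervals are disjoint. In particular, the vertical
interval of the group of $p$ contains the heights of $p$ and of its leader,
and it contains the height of no other open leader. Therefore the leader of
$p$ is either the lowest open leader at or above the height of $p$, or the
highest open leader below it.

For each $p\in T$ we record one of three options: $p$ is a leader, its leader
is the first of these two candidates, or its leader is the second. We also
record whether $p$ is the last point of its group. From $T$ and this word
over six letters, one can repeat the scan and recover the groups, and hence
$\Dcal$. With $\lambda=m/n\le1$, the number of descriptions is at most
\[
\sum_{t\le4m}\binom nt6^t\le\lambda^{-4m}(1+6\lambda)^n
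\le\Big(\frac nm\Big)^{4m}e^{6m}\le\Big(\frac{5n}{m}\Big)^{4m}. \qedhere
\]
\end{proof}

\subsection{Combinatorial discrepancy and repair cost}
\label{sec:random}
We now let $\chi$ be random. The families counted in Lemma~\ref{lem:count}
depend only on $P$, so we can take a union bound over them.

\begin{lemma}
\label{lem:rare}
For every $k\ge1$, we have
$\E\,D_k(\chi)\le15\,n\,e^{-\eta\theta/4-\eta^2k/8}$.
\end{lemma}

\begin{proof}
Let $R$ contain exactly $k$ points of $P$. Since
$\E\,e^{\eta\chi(P\cap R)}=(\cosh\eta)^k\le e^{\eta^2k/2}$, Markov's
inequality gives
\[
\Pr[v(R)>0]=\Pr[\chi(P\cap R)>\eta k+\theta]
\le e^{-\eta\theta-\eta^2k/2}=:q .
\]
For pairwise disjoint rectangles these events are independent. Put
$a=5nq^{1/4}$. By Lemma~\ref{lem:count},
\[
\Pr[D_k(\chi)\ge m]\le\Big(\frac{5n}{m}\Big)^{4m}q^m=\Big(\frac am\Big)^{4m}
\]
for $1\le m\le n$, and the probability is zero for $m>n$. We sum over
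$m\ge1$. The terms with $m\le2a$ contribute at most $2a$. A term with $m>2a$
is at most $a\,2^{-(4m-1)}$, so these terms contribute at most $a$ in total.
Hence $\E\,D_k(\chi)\le3a$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:repair}]
Let $r=e^{-\eta^2/8}$, so that $1-r\ge\eta^2/16$. Since
$(k+1)^4\le24\binom{k+4}{4}$, we have
$\sum_{k\ge0}(k+1)^4r^k\le24(1-r)^{-5}$. Lemmas~\ref{lem:cost}
and~\ref{lem:rare} now give
\[
\E\,\rep(\chi)\le135\,n\,e^{-\eta\theta/4}\sum_{k\ge1}(k+1)^4r^k
\le135\cdot24\cdot16^5\,\eta^{-10}e^{-\eta\theta/4}\,n
\le2^{32}\,\eta^{-10}e^{-\eta\theta/4}\,n .
\]
The assumption on $\theta$ gives $e^{-\eta\theta/4}\le\eta^{43}$, and
$\eta\le\frac12$ gives $2^{32}\le\eta^{-32}$. Therefore
$\E\,\rep(\chi)\le\eta n$.
\end{proof}

\end{document}
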